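# Unconditional convergence to equilibrium for the spatially inhomogeneous Boltzmann equation for fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann–Fermi–Dirac equation on the three-dimensional torus with weak-coupling collision kernels, including that of the screened Coulomb potential. We prove that every finite-energy solution conserves energy and converges strongly to the equilibrium with the same mass, momentum and energy. No smallness, regularity, lower bound or higher moment is assumed. The starting point is Lu's classification of equilibria and the gain/loss formula behind it. The main step shows that no energy escapes to infinite velocity as $t\to\infty$.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/\mathbb Z)^3$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. An elastic collision is a rectangle with vertices
$$v,\qquad v'=v+p,\qquad v'_*=v+q,\qquad v_*=v+p+q,\qquad p\perp q .$$
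With the usual abbreviations $f'=f(v')$ and so on, put
$$G=f'f'_*(1-f)(1-f_*),\qquad L=ff_*(1-f')(1-f'_*).$$
The Boltzmann–Fermi–Dirac equation is
$$\partial_tf+v\cdot\nabla_xf=Q=Q^+-Q^-,\qquad (Q^+,Q^-)=\int W(|p|,|q|)\,(G,L)\,\delta(p\cdot q)\,dp\,dq. \tag{1.1}$$
In the $\sigma$-representation the kernel is $\frac14|v-v_*|W$. We make two assumptions.

**(W1)** $W$ is symmetric and positive a.e., and $0\le W(s,s')\le C\langle\min(s,s')\rangle^{-4}$.

**(W2)** For every $a$ there is a compact interval $I\subset[a,\infty)$ of positive length with $\liminf_{s'\to\infty}\inf_{s\in I}W(s,s')>0$.

The weak-coupling kernel of a radial pair potential $\phi$ is $W=(\hat\phi(s)-\hat\phi(s'))^2$; see [BCEP, ESY]. It satisfies both assumptions if $\hat\phi$ is continuous, is $O(s^{-2})$, and has null level sets. Gaussian and screened Coulomb (Yukawa) potentials are examples.

A *solution* is a distributional solution $f\in C([0,\infty);L^1(\mathbb T^3\times\mathbb R^3))$ of (1.1) with $0\le f\le1$ and $\int|v|^2f(t)\le\int|v|^2f(0)<\infty$.

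An *equilibrium* is a Fermi–Dirac distribution $(1+e^{b|v-v_0|^2-c})^{-1}$ with $b>0$, or the indicator function of a ball. We use the following classification.

**Theorem A** (Lu [Lu1, Lu3]). *Let $0\le u\le1$ and $0<\int\langle v\rangle^2u\,dv<\infty$. Exactly one equilibrium has the mass, momentum and energy of $u$. If $u$ satisfies $G=L$ a.e., then $u$ is that equilibrium.*

### The result

**Theorem 1.** *Assume (W1) and (W2). Let $0\le f^{\rm in}\le1$ and $0<\int\langle v\rangle^2f^{\rm in}\,dx\,dv<\infty$. A solution with datum $f^{\rm in}$ exists. Every such solution conserves mass, momentum and energy, and*
$$\lim_{t\to\infty}\int_{\mathbb T^3\times\mathbb R^3}\langle v\rangle^2\,|f(t,x,v)-F(v)|\,dx\,dv=0,$$
*where $F$ is the equilibrium with the mass, momentum and energy of $f^{\rm in}$.*

Existence follows by known methods and is included for completeness. The new assertions are energy conservation and convergence for every solution. We claim neither uniqueness nor a rate.

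### Previous results

Global large-data solutions of the inhomogeneous equation were constructed for various kernels by Dolbeault [Do], Lions [Li] and Lu [Lu2]. Dolbeault also discusses long-time behaviour for integrable kernels, a class that excludes ours. Convergence to the equilibrium determined by the data was known near equilibrium [OW] and for small relative entropy [WXZ]. Liu and Lu [LL] record that no strong convergence result was available for general inhomogeneous data.

For spatially homogeneous solutions, strong convergence was proved at high temperature by Lu and Wennberg [LW], and at all temperatures by Liu and Lu [LL]. For soft potentials, [LL] needs more than four moments and gives convergence in time average. Borsoni and Lods [BL] obtain rates for hard potentials and a small quantum parameter.

For the classical inhomogeneous equation, the convergence theorems of Desvillettes–Villani [DV] and Lee [Lee] assume uniform-in-time bounds on the solution, and the unconditional problem is open [HJKLP]. For the Landau–Fermi–Dirac equation, Golding and Henderson [GH] construct global smooth solutions. Their bounds grow exponentially in time, and they leave the long-time behaviour open.

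### Method

Lu's classification rests on writing the equilibrium equation as $u=I_u/(I_u+J_u)$, where the gain and loss rates $I_u,J_u$ are Lipschitz from $L^1$ to $L^\infty$, and on showing that the degenerate solutions are balls. We use this idea twice.

1. Combined with the quartic positivity observed in [LL], it gives $f(t)\to F$ in $L^1$, for an equilibrium $F$ whose energy might be too small (§3).
2. In quantitative form, it shows that up to time $T$ the solution is far from $F$ only on a set of $(t,x)$ of measure $O(T^{0.29})$ (§6).

Outside that set, the energy carried at speed $R$ produces entropy at rate $R^{-3}$. An averaging lemma (§4) and an inequality for three vertices of a rectangle (§5) limit the spatial concentration of fast particles (§7). It follows that energy cannot travel beyond speeds of order $(T\log T)^{1/3}$ in time $T$. A loss of energy would therefore produce entropy of order $\int^\infty dt/(t\log t)=\infty$, which is impossible (§8). The use of entropy production to control tails has a homogeneous precedent in [CCL].

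**Notation.** Implicit constants may depend on $W$, on the solution and on fixed small parameters. They never depend on $t,x,T$ or on the velocity scales $r,R,\ell$. We write $B_a=\{|v|\le a\}$ and $\bar g=\int_{\mathbb T^3}g\,dx$. For $T\ge1$ we put
$$[\![a]\!]=\int_0^T\!\!\int_{\mathbb T^3}a\,dx\,dt .$$

## 2. Basic estimates

The measure $d\Lambda=\delta(p\cdot q)\,dv\,dp\,dq$ is invariant under the symmetries of the rectangle. For fixed $v$, with $s=|p|$,
$$\delta(p\cdot q)\,dp\,dq=\frac{dp}{|p|}\,d\mathcal H^2_{p^\perp}(q)=\frac{dv'_*}{|v-v'_*|}\,s\,ds\,d\varphi=\frac{dv_*}{|v-v_*|}\,s\,ds\,d\varphi. \tag{2.1}$$
Here $\varphi$ is the azimuth of $p$ about $q$ in the second form and about $v_*-v$ in the third. In the third form $s<|v-v_*|$.

Parametrising a rectangle by its centre and its diagonals gives, for bounded real $h$ of compact support,
$$\int hh_*h'h'_*\,d\Lambda=\frac14\int_{\mathbb R^3}\int_0^\infty r^3\Big(\int_{\mathbb S^2}h(c+\tfrac r2\omega)\,h(c-\tfrac r2\omega)\,d\omega\Big)^2dr\,dc. \tag{2.2}$$
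This is nonnegative. It is positive when $h$ is the indicator of a set of positive measure.

Let $\rho=\int f\,dv$ and $e=\int\langle v\rangle^2f\,dv$, so that $\int e\,dx\lesssim1$. Splitting at $|v|=e^{1/5}$ and applying Hölder's inequality gives $\rho\le\int f^{4/5}dv\lesssim e^{3/5}$. In the collision integral we may restrict by symmetry to $|p|\le|q|$, where $W\lesssim\langle p\rangle^{-4}$. Then (2.1) gives
$$Q^\pm\lesssim\int\frac{f(u)\,du}{\langle u-v\rangle}\lesssim\rho^{2/3}\lesssim e^{2/5},\qquad \int Q^+dv=\int Q^-dv\lesssim e. \tag{2.3}$$
In particular, a solution is absolutely continuous along almost every characteristic.

For bounded $\psi$,
$$\int Q\psi\,dv=\frac12\int WL\,\Delta\psi\,d\Lambda,\qquad\Delta\psi=\psi'+\psi'_*-\psi-\psi_*. \tag{2.4}$$
Thus mass is conserved. Momentum is conserved by dominated convergence: uniformly Lipschitz truncations of $v_i$ satisfy $|\Delta\psi|\lesssim\min(|p|,|q|)$, and $\int WL\min(|p|,|q|)\,d\Lambda\lesssim e$.

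Define
$$d=\int W(\sqrt G-\sqrt L)^2\delta(p\cdot q)\,dp\,dq,\qquad D=\int d\,dv,$$
$$S(f)=-\int\big(f\log f+(1-f)\log(1-f)\big)\,dx\,dv .$$
We have
$$|S(f)-S(g)|\lesssim\int|f-g|^{4/5}\lesssim\|\langle v\rangle(f-g)\|_1^{4/5}.$$
So $S$ is bounded and $L^1$-continuous on sets of bounded mass and energy.

**Lemma 2.** *Every solution satisfies $S(f(t_2))-S(f(t_1))\ge\frac12\int_{t_1}^{t_2}\!\int D\,dx\,dt$. Hence $\int_0^\infty\!\int D\,dx\,dt<\infty$.*

*Proof.* Let $\xi_n(y)$ be the truncation of $\log\frac y{1-y}$ to $[-n,n]$. Apply the chain rule to $\int_0^f\xi_n$, and (2.4) to $\psi=\xi_n(f)$. We have
$$L\,\Delta\psi\le L\big(|\log f|+|\log f_*|+|\log(1-f')|+|\log(1-f'_*)|\big)\lesssim f^{4/5}f_*+ff_*^{4/5}.$$
The right side has $W\,d\Lambda$-integral $O(e)$. Fatou's lemma gives
$$S(f(t_2))-S(f(t_1))\ge\frac12\int_{t_1}^{t_2}\!\!\int\!\!\int WL\log(L/G)\,d\Lambda\,dx\,dt .$$
Finally, $L\log(L/G)\ge L-G+(\sqrt L-\sqrt G)^2$ and $\int W(L-G)\,d\Lambda=0$. ∎

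By Cauchy–Schwarz and (2.3),
$$|Q|\lesssim d^{1/2}e^{1/5},\qquad\int|Q|\,dv\lesssim(De)^{1/2}. \tag{2.5}$$
Suppose $0\le g\le1$ is supported in $|v|\le2R$, and let $\rho_g=\int g\,dv\lesssim R^3$. Then Lemma 2 and Hölder's inequality give
$$[\![\textstyle\int g|Q|\,dv]\!]\lesssim[\![\rho_g\,e^{2/5}]\!]^{1/2}\lesssim R^{3/5}\,T^{1/5}\,[\![\rho_g]\!]^{3/10}. \tag{2.6}$$

We shall also use the Radon transform $\mathcal Rw(\omega,y)=\int_{v\cdot\omega=y}w$. The Fourier slice theorem gives
$$\|\mathcal Rw\|^2_{L^2(\mathbb S^2\times\mathbb R)}=c\int|\hat w(\xi)|^2|\xi|^{-2}d\xi,\qquad\|\partial_y\mathcal Rw\|_2=c'\|w\|_2. \tag{2.7}$$
The use of such smoothing in collision integrals goes back to [Li].

## 3. Existence, and convergence in $L^1$

In this section, weak convergence means weak-* convergence in $L^\infty(\mathbb R^3)$.

**Lemma 3.** *If $K\in L^1(\Lambda)$, the form $\int K\,u_0(v)u_1(v+p)u_2(v+q)\,d\Lambda$ is jointly sequentially weakly continuous. By symmetry, the same holds for any three distinct vertices.*

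*Proof.* By density we may take $K=K_1(v,p)K_2(v+q)$ with $K_1,K_2$ continuous and compactly supported. The form is then
$$\int K_1\,u_0(v)u_1(v+p)\,\mathcal R(K_2u_2)(\hat p,\hat p\cdot v)\,\frac{dv\,dp}{|p|},\qquad\hat p=\frac p{|p|}.$$
By (2.7), the Radon transforms converge strongly in $L^2$. The image of the measure $|K_1||p|^{-1}dv\,dp$ under $(v,p)\mapsto(\hat p,\hat p\cdot v)$ has a bounded, compactly supported density. The tensor products $u_0\otimes u_1$ converge weakly. These three facts give the claim. ∎

The averaging lemma of [GLPS] states that if $f^n$ and $(\partial_t+v\cdot\nabla_x)f^n$ are bounded in $L^2_{\rm loc}$, then $\int f^n\psi\,dv$ is relatively compact in $L^2_{\rm loc}$ for each $\psi\in C_c^\infty$. Together with (2.3) and a diagonal argument, it yields the following.

**(C)** A sequence of solutions with bounded mass and energy has a subsequence for which $f^n(t,x,\cdot)$ converges weakly for a.e. $(t,x)$. The kernels may vary, subject to the upper bound in (W1).

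**Existence.** The kernels $W1_{\max(|p|,|q|)\le n}$ are integrable. Dolbeault's fixed-point construction [Do], which is unchanged on the torus, gives global solutions $0\le f^n\le1$. They conserve energy because the velocity jumps are bounded.

Apply (C). Collisions with $\max(|p|,|q|)>a$ contribute $O(\rho/a)$ to $Q^\pm$. The remaining part passes to the limit by Lemma 3, because the quartic terms of $G-L$ cancel. By (2.3), the maps $t\mapsto f^n(t,x+tv,v)$ are uniformly Lipschitz in $L^1$. Hence the limit is continuous in $L^1$, attains the datum and satisfies the energy inequality.

**Lemma 4.** *Let $0\le u_n\le1$, $u_n\rightharpoonup u$ and $D(u_n)\to0$. Then $u_n\to u$ in $L^2_{\rm loc}$, and $u$ satisfies $G=L$ a.e.*

*Proof.* Fix $a$, and let $\chi$ be the indicator that all four vertices lie in $B_a$. Following Lu, put
$$\begin{aligned}I_u&=\int\chi\,u'u'_*(1-u_*)\,\delta(p\cdot q)\,dp\,dq,\\ J_u&=\int\chi\,u_*(1-u')(1-u'_*)\,\delta(p\cdot q)\,dp\,dq.\end{aligned} \tag{3.1}$$
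The integrand of $I_u+J_u$ is $\chi k(u)$, where $k(u)=u'u'_*+u_*-u_*u'-u_*u'_*$ has no cubic term. Moreover,
$$G-L=u'u'_*-u'u'_*u_*-u\,k(u). \tag{3.2}$$

Let $h_n=u_n-u$, and pass to a subsequence with $h_n^2\rightharpoonup\varsigma$. Then $0\le\varsigma\le u(1-u)$. Since $W>0$ a.e., $G(u_n)-L(u_n)\to0$ locally in $\Lambda$-measure.

Multiply (3.2) for $u_n$ by $\chi h_n(v)$, integrate, and apply Lemma 3 to the three terms.

- The first term tends to $0$.
- In the second, expand $u_n=u+h_n$. Each product containing a factor $u$ tends to $0$. What remains is $-\int\chi\,h_nh_{n*}h_n'h'_{n*}\,d\Lambda$, which is nonpositive by (2.2).
- The third tends to $-\int\varsigma\,(I_u+J_u)\,dv$, because $h_nu_n\rightharpoonup\varsigma$.

Thus $I_u=0$ a.e. on the set $E=\{\varsigma>0\}\cap B_a$. Since $0<u<1$ on $E$, this forces $\int1_E^{\otimes4}d\Lambda=0$. By (2.2), $E$ is null. So the convergence is strong, and $G=L$ follows. ∎

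**Proposition 5.** *Every nonzero solution converges in $L^1$ to an equilibrium $F(v)$ with the same mass and momentum, and $\int|v|^2F\le\int|v|^2f^{\rm in}$. If $F$ is the indicator of a ball, then $f\equiv F$.*

*Proof.* Let $t_n\to\infty$. By Lemma 2, (C) and Lemma 4, a subsequence of $f(t_n+\cdot)$ converges in $L^1_{\rm loc}(dt;L^1_{x,v})$ to a function $g$ with $G=L$. By (2.5), the collision terms tend to $0$ in the same space. Hence $g(t,x,v)=g_0(x-tv,v)$, and $f(t_n)\to g_0$ in $L^1$.

Now $g$ is itself a solution. By what was just proved, $g(t)$ converges strongly along some sequence $t\to\infty$. Its weak limit is $\bar g_0$ by the Riemann–Lebesgue lemma, while $\|g(t)-\bar g_0\|_1$ is constant. Therefore $g_0=\bar g_0$. By Theorem A, $g_0$ is an equilibrium.

All limit points have the same mass, the same momentum and the same entropy $S_\infty=\lim S(f(t))$. If $S_\infty=0$, they are all the same ball. In that case Lemma 2 gives $D\equiv0$. Then $\|f(t)-F\|_1$ is constant, so it is zero.

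If $S_\infty>0$, any two limit points $F_1,F_2$ are Fermi–Dirac distributions. The relative Fermi entropy of $F_1$ with respect to $F_2$ then equals $b_2\int|v|^2(F_1-F_2)$, and symmetrically. Both relative entropies are nonnegative, so both vanish and $F_1=F_2$.

The energy bound is Fatou's lemma. ∎

From now on $f$ is a fixed solution whose limit $F$ is a Fermi–Dirac distribution. It remains to prove that energy is conserved and that $F$ carries all of it.

## 4. A long-time averaging lemma

Put
$$Z(u,w)=\iint\frac{u(v)\,w(v_*)}{\langle v-v_*\rangle^2}\,dv\,dv_*,\qquad Z(u)=Z(u,u),$$
extended sesquilinearly to complex functions. This is an inner product, since $\langle\cdot\rangle^{-2}$ has positive Fourier transform. Clearly $Z(u)\le\|u\|_1^2$. If $u\ge0$ is supported in $B_{2R}$ with $R\ge1$, then $\|u\|_1^2\lesssim R^2Z(u)$.

The next lemma is related to the duality averaging lemmas of [AL, JLT].

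**Lemma 6.** *Let $R,T\ge1$, and let $0\le g\le1$ on $[0,T]\times\mathbb T^3\times\mathbb R^3$ be supported in $|v|\le2R$. Suppose $g^2$ is absolutely continuous along a.e. characteristic, with $(\partial_t+v\cdot\nabla_x)g^2\le\Sigma$ and $\Sigma\ge0$. Then, for every $\varepsilon>0$,*
$$\int_0^T\|Z(g-\bar g)\|_{L^{3/2}_x}\,dt\le C_\varepsilon(TR)^\varepsilon(R^{-2}+V),\qquad V=\|g(0)\|_2^2+\|\Sigma\|_1 .$$

*Proof.* Extend $g$ by zero in time. The total variation of $g^2$ along characteristics, integrated in $(x,v)$, is at most $2V$. Since $(a-b)^2\le|a^2-b^2|$ for $a,b\ge0$,
$$\|g(t+h,x+hv,v)-g\|_2^2\le2|h|V,\qquad\|g\|_2^2\le TV.$$

Let $\hat g(\tau,k,v)$ be the Fourier transform in $(t,x)$. Taking $h=1/(4\lambda)$ shows that the region $\lambda\le|\tau+k\cdot v|\le2\lambda$ contributes at most $CV\min(T,\lambda^{-1})$ to $\|\hat g\|_2^2$. Summing over dyadic $\lambda$, for $0<\varepsilon<1$,
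$$\sum_k\iint|\tau+k\cdot v|^{1-\varepsilon}|\hat g|^2\,d\tau\,dv\lesssim T^\varepsilon V.$$
For $k\ne0$, integrating first over planes normal to $k$ gives
$$\int_{B_{2R}}\frac{dv_*}{\langle v-v_*\rangle^2\,|\tau+k\cdot v_*|^{1-\varepsilon}}\lesssim\log(2R)\,R^\varepsilon\,|k|^{\varepsilon-1}.$$
By Schur's test,
$$\sum_{k\ne0}|k|^{1-\varepsilon}\int Z(\hat g)\,d\tau\lesssim(TR)^{2\varepsilon}V .$$

The embedding $H^{(1-\varepsilon)/2}(\mathbb T^3)\subset L^{6/(2+\varepsilon)}$ holds for Hilbert-valued functions. So $a(t)=\|Z(g-\bar g)\|_{3/(2+\varepsilon)}$ satisfies $\int_0^Ta\,dt\lesssim(TR)^{2\varepsilon}V$.

Finally, $Z(g-\bar g)\lesssim R^6$. With $\vartheta=\varepsilon/(2+\varepsilon)$, interpolation gives
$$\|Z(g-\bar g)\|_{3/2}\lesssim a^{1-\vartheta}R^{6\vartheta}\le(a+T^{-1}R^{-2})(TR^8)^\vartheta .$$
Integrate in time and rename $\varepsilon$. ∎

### Dyadic quantities

From now on $r,R\in\{1,2,4,\dots\}$. Put
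$$f_R=f\,1_{R\le\langle v\rangle<2R},\qquad\rho_R=\int f_R\,dv,\qquad m_R=\int\rho_R\,dx,\qquad Z_R=Z(f_R),\qquad y_R=R^2Z_R,$$
$$\mu_R=\int_0^Tm_R\,dt,\qquad Y_R=\int_0^T\|y_R\|_{3/2}\,dt,\qquad\Theta_R=R^2[\![\textstyle\int f_RQ^+dv]\!].$$
A tilde denotes the sum over three neighbouring shells. For example, $\tilde f_R=f_{R/2}+f_R+f_{2R}$, with $f_{1/2}=0$.

We have $\sum_RR^2m_R\lesssim1$, $\rho_R\le R^{-2}e$ and $\rho_R^2\lesssim y_R$. Using $Z_R\le\rho_R^{1/2}Z_R^{3/4}$ and Hölder's inequality for the last bound,
$$\int_0^T\|\rho_R\|_3^2\,dt\lesssim Y_R,\qquad[\![Z_R]\!]\le R^{-2}Y_R,\qquad[\![Z_R]\!]\lesssim R^{-2}\mu_R^{1/4}Y_R^{3/4}. \tag{4.1}$$

Apply Lemma 6 to $f_R$, noting that $Z(\bar f_R)\le m_R^2\lesssim R^{-2}m_R$. The choice $\Sigma=2f_RQ^+$ gives
$$Y_R\lesssim\mu_R+(TR)^\varepsilon(1+\Theta_R). \tag{4.2}$$
The choice $\Sigma=2f_R|Q|$, together with (2.6), gives
$$\int_0^T\|Z(f_R-\bar f_R)\|_{3/2}\,dt\lesssim(TR)^\varepsilon R^{3/5}T^{1/5}(1+\mu_R)^{3/10}, \tag{4.3}$$
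$$Y_R\lesssim\mu_R+R^3\,T^{1/5+\varepsilon}(1+\mu_R)^{3/10}. \tag{4.4}$$

## 5. Three vertices of a rectangle

For $0\le u,w\le1$ with finite masses $\rho_u,\rho_w$, define
$$\mathcal T(u,w)=\int_{|p|\le|q|}\langle p\rangle^{-3}\,u(v)\,u(v+p)\,w(v+q)\,d\Lambda .$$

**Lemma 7.** *We have*
$$\mathcal T(u,w)\lesssim Z(u)^{2/3}\rho_u^{1/3}\rho_w^{2/3}, \tag{5.1}$$
$$\mathcal T(u,w)\lesssim(\rho_u\rho_w)^{5/12}\,Z(u)^{1/3}Z(w)^{1/6}\big(Z(u)+Z(u,w)\big)^{1/4}. \tag{5.2}$$

*Proof.* Set
$$\kappa(\omega,y,s)=\langle s\rangle^{-3}\int_{v\cdot\omega=y}u(v)u(v+s\omega),\qquad\Phi=\int_0^\infty\kappa\,s\,ds,\qquad\Gamma(\omega)=\int\Phi\,dy .$$
By (2.1), $\mathcal T\le\iint\Phi\,\mathcal Rw\,d\omega\,dy$. Also
$$\int\kappa\,ds\le\rho_u,\qquad\int\kappa\,dy\le\rho_u,\qquad\iiint\kappa\,s^2\,ds\,dy\,d\omega\le Z(u).$$
Cauchy–Schwarz in $s$ gives $\|\Phi\|_2^2\le\rho_uZ(u)$. For every $b>0$ we have $\Gamma\le\rho_ub^2+b^{-1}\iint\kappa s^2\,ds\,dy$. Optimising in $b$ gives
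$$\|\Gamma\|_{L^{3/2}(\mathbb S^2)}\lesssim\rho_u^{1/3}Z(u)^{2/3}.$$

The one-dimensional inequality $\|\gamma\|_\infty^3\lesssim\|\gamma\|_1\|\gamma'\|_2^2$ and (2.7) give the following elementary relative of the Oberlin–Stein estimate [OS]:
$$\big\|\sup_y|\mathcal Rw|\big\|^3_{L^3(\mathbb S^2)}\lesssim\|w\|_1\|w\|_2^2. \tag{5.3}$$
Since $\|w\|_2^2\le\rho_w$, Hölder's inequality on $\mathbb S^2$ proves (5.1).

For (5.2), let $w_h$ be a standard mollification of $w$ at scale $h\le1$. Then $\|w_h\|_2^2\lesssim h^{-3}Z(w)$. By (2.7), $\|\mathcal R(w-w_h)\|_2\lesssim h\rho_w^{1/2}$. Use Cauchy–Schwarz for $w-w_h$ and (5.3) for $w_h$. This gives $\mathcal T\lesssim hA+B/h$, where
$$A=\big(\rho_u\rho_w(Z(u)+Z(u,w))\big)^{1/2},\qquad B=Z(u)^{2/3}\big(\rho_u\rho_wZ(w)\big)^{1/3}.$$
Discarding the factor $u(v+p)$ also gives
$$\mathcal T\lesssim\iint\frac{u(v)w(v_*)}{\langle v-v_*\rangle}\,dv\,dv_*\le A .$$
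If $B\le A$, take $h=\sqrt{B/A}$. Otherwise use $\mathcal T\lesssim A$. In both cases $\mathcal T\lesssim\sqrt{AB}$, which is (5.2). ∎

We need three consequences, valid pointwise in $(t,x)$:
$$\mathcal T(\tilde f_R,w)\lesssim R^{-2}\,e^{1/3}\,\tilde y_R^{2/3}\rho_w^{2/3}, \tag{5.4}$$
$$\mathcal T(\tilde f_R,f_r)\lesssim R^{-1}r^{-7/6}\,e^{1/3}(\tilde y_R+y_r)\qquad(r\le R), \tag{5.5}$$
$$\mathcal T(\tilde f_R,f_r)\lesssim r^{-1}R^{-7/6}\,e^{1/3}\,\tilde y_R^{2/3}(\tilde y_R+y_r)^{1/3}\qquad(r\ge R). \tag{5.6}$$
The first follows from (5.1). For the other two, use (5.2) with $Z(u,w)^2\le Z(u)Z(w)$. Bound a one-third power of the mass at the larger scale by $e^{1/3}\max(r,R)^{-2/3}$, and bound the remaining masses by $\rho\lesssim y^{1/2}$. For $r\le R$, the resulting prefactor is $R^{-4/3}r^{-5/6}\le R^{-1}r^{-7/6}$.

These bounds will be integrated using $\int e^{1/3}y\,dx\lesssim\|y\|_{3/2}$.

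## 6. The bad set and the friction inequality

For $0<\eta<1$, define the bad set and its size by
$$H_\eta=\{(t,x):\|f(t,x,\cdot)-F\|_{L^1(B_{1/\eta})}>\eta\},\qquad\mathcal H_\eta(T)=\int_0^T|\{x:(t,x)\in H_\eta\}|^{2/3}\,dt .$$
Note that $[\![1_{H_\eta}]\!]\le\mathcal H_\eta(T)\le T$.

**Lemma 8.** *For every $\eta$, we have $\mathcal H_\eta(T)\le C_\eta T^{0.29}$.*

*Proof.* Put $a=1/\eta$ and $\eta_1=\eta/(2|B_a|)$, and let $g=(|f-F|-\eta_1)_+1_{B_a}$. On $H_\eta$ we have $\int g\,dv\ge\eta/2$. By Proposition 5, $\int\bar g\,dv\to0$ as $t\to\infty$. So $Z(g-\bar g)\ge c>0$ on $H_\eta$ for large $t$.

Since $(\partial_t+v\cdot\nabla_x)g^2\le2g|Q|$, Lemma 6 and (2.6) give
$$\mathcal H_\eta(T)\lesssim T^{1/5+\varepsilon}(1+[\![\rho_g]\!])^{3/10}. \tag{6.1}$$

We bound $[\![\rho_g]\!]$ by Lu's formula. Define $I_u,J_u$ by (3.1), with $\chi$ replaced by $W1_{1\le|p|,|q|\le2}$. On $B_a$ we have
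$$I_F+J_F\ge c>0,\qquad F=\frac{I_F}{I_F+J_F},\qquad|I_f-f(I_f+J_f)|\lesssim d^{1/2}.$$
By (2.1), also $|I_f-I_F|+|J_f-J_F|\lesssim\|f-F\|_{L^1(B_{a+4})}$ on $B_a$.

It follows that, for $\eta'\le1/(a+4)$ and $(t,x)\notin H_{\eta'}$,
$$|f-F|\le C(d^{1/2}+\eta')\quad\text{on }B_a,$$
with $C$ independent of $\eta'$. Choose $\eta'$ with $C\eta'\le\eta_1/2$. Outside $H_{\eta'}$, the function $d$ is then bounded below wherever $g>0$, so $g\lesssim d$. By Lemma 2, $[\![\rho_g]\!]\lesssim1+\mathcal H_{\eta'}(T)$.

Suppose $\mathcal H_\eta\le C_\eta T^\theta$ for all $\eta$. By (6.1), the same then holds with exponent $\frac15+\varepsilon+\frac3{10}\theta$. Starting from $\theta=1$, finitely many iterations reach any exponent above $2/7$, and $2/7<0.29$. ∎

**Lemma 9** (friction). *For each $0<\beta<1$ there are $\eta$, $R_\beta$ and $C_\beta$ such that, for $R\ge R_\beta$ and $(t,x)\notin H_\eta$,*
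$$\rho_R\le\beta\tilde\rho_R+C_\beta R\,(D+\tilde Z_R), \tag{6.2}$$
$$R^{-1}\int f_R^2\,dv\le C_\beta\Big(\int f_RQ^-dv+\tilde Z_R\Big). \tag{6.3}$$

*Proof.* Let $\sigma=\int_{B_1}F$. Choose an interval $I\subset[1,\infty)$ as in (W2), and then $\eta\le1/(1+\max I)$, such that
$$\gamma:=|B_1|\sup_{|u|\ge\min I-1}F(u)+\eta\le\frac{\beta\sigma}{32} .$$
Consider the collisions
$$\Omega=\{R\le\langle v\rangle<2R,\ |v_*|\le1,\ |p|\in I\}.$$
They move a slow particle to a region where $F$ is small. For large $R$ we have $W\ge c_0>0$ on $\Omega$, and both $|v-v_*|$ and $|v-v'_*|$ lie in $[R/2,4R]$.

Put $c_1=2\pi\int_Is\,ds$. For fixed $v$, integrate over $\Omega$ with the measure (2.1). Outside $H_\eta$ we get
$$\int_\Omega f_*\ge\frac{c_1(\sigma-\gamma)}{4R},\qquad\int_\Omega f'_*\le\frac{2c_1\gamma}R,\qquad\int_\Omega f'\le\pi\int_{|p|\in I}f(v+p)\,dp .$$
The last bound holds because plane sections of $B_1$ have area at most $\pi$. Since $L\ge f(f_*-f'_*-f')$,
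$$\int_\Omega L\ge f(v)\Big(\frac{c_1\sigma}{8R}-\pi\int_{|p|\in I}f(v+p)\,dp\Big). \tag{6.4}$$
Multiplying by $f_R$ and integrating in $v$ proves (6.3).

By symmetry, the bound on $\int_\Omega f'_*$ also holds with $v'$ fixed instead of $v$. Hence $\int_\Omega G\,d\Lambda\le2c_1\gamma\tilde\rho_R/R$. Now (6.4) and $(\sqrt L-\sqrt G)^2\ge L/2-G$ give
$$\frac D{c_0}\ge\frac{c_1\sigma}{16R}(\rho_R-\beta\tilde\rho_R)-C\tilde Z_R ,$$
which is (6.2). ∎

## 7. Bounds on fast particles

Fix $\alpha=10^{-4}$ and $N=10^4$. Let $r_0$ be the dyadic number in $[T^\alpha,2T^\alpha)$.

**Proposition 10.** *For large $T$,*
$$\mu_R\lesssim T^{1/3}+TR^{-N}\quad(R\ge1),\qquad Y_R\lesssim T^{1/3+16\alpha}R^\alpha\quad(R\ge r_0).$$

*Proof.* Apply Lemma 9 with $\beta=2^{-N-3}$, and write $H=H_\eta$. Put
$$\mu_*=T^{1/3}+\sup_{R\ge r_0}\mu_R,\qquad U_R=R\,[\![1_{H^c}\textstyle\int f_R^2\,dv]\!].$$

**Step 1. We show that $Y_R\lesssim r_0^{16}R^\alpha\mu_*$ for $R\ge r_0$.**

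For $A\ge1$ define
$$\lambda_R=R^\alpha\max(1,R/A)^{5/2},\qquad X=\sup_{R\ge r_0}\frac{Y_R+U_R}{\lambda_R},\qquad X_1=X+r_0^{16}\mu_* .$$
We have $U_R\le R\mu_R$, and $\Theta_R\lesssim R^2T$ by (2.3). So $X$ is finite by (4.2). All constants below are independent of $A$. For $r_0\le R<8r_0$, (4.4) gives $Y_R+U_R\lesssim r_0^3\mu_*$.

Let $R\ge8r_0$. We claim that
$$\Theta_R\lesssim R^{-\alpha/30}\lambda_RX_1. \tag{7.1}$$
Start from
$$\int f_RQ^+dv\lesssim\int_{|p|\le|q|}\langle p\rangle^{-4}f_R(v)f(v+p)f(v+q)\,d\Lambda .$$
Put $s_0=r_0^{-2}R^{-\alpha/8}$ and split the integral into four regions. In regions (b)–(d) we have $f(v+p)=\tilde f_R(v+p)$.

*(a) The region $|p|>R/2$.* Let $r$ be the larger of the shell indices of $v+p$ and $v+q$. Conservation of energy in the collision gives $r\ge R/2$.

If $v+q$ lies in shell $r$, then $|q|\gtrsim r$, and we discard $f(v+p)$. If $v+p$ lies in shell $r$, then $r\lesssim|p|\le|q|\lesssim r$, and we discard $f(v+q)$. In either case, (2.1) bounds the contribution by
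$$CR^{-2}r^{-1}\rho_R\rho_r\lesssim(Z_RZ_r)^{1/2}.$$

*(b) The region $s_0\le|p|\le R/2$, $\langle v+q\rangle<r_0$.* The integral over $q\in p^\perp$ is at most $\pi r_0^2$. So the contribution is $O(r_0^2s_0^{-1}\tilde Z_R)$.

By (4.1), regions (a) and (b) together contribute to $\Theta_R$ at most a constant times
$$r_0^4R^{\alpha/8}\mu_*^{1/4}X^{3/4}\sum_{r\ge R/2}\frac Rr(\lambda_R\lambda_r)^{3/8}\lesssim R^{\alpha/8}\lambda_R^{3/4}X_1\le R^{-\alpha/8}\lambda_RX_1 .$$
The sum converges because $\frac38(\frac52+\alpha)<1$.

*(c) The region $|p|<s_0$, $\langle v+q\rangle<r_0$.* Here $|q|\ge R/2$. Outside $H$, use $2ff'\le f^2+f'^2$ and apply (2.1) with $v$ or $v'$ fixed. The contribution to $\Theta_R$ is at most
$$Cs_0^2r_0^3\,\tilde U_R\lesssim R^{-\alpha/4}\lambda_RX .$$
On $H$, use (5.4) with $\rho_w\lesssim r_0^3$. By Hölder's inequality and Lemma 8, the contribution is at most
$$Cr_0^2\,[\![e^{1/3}\tilde y_R^{2/3}1_H]\!]\lesssim r_0^2\,\tilde Y_R^{2/3}\,\mathcal H_\eta(T)^{1/3}\lesssim R^{-\alpha/3}\lambda_RX_1 .$$

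*(d) The region $|p|\le R/2$, $\langle v+q\rangle\ge r_0$.* The contribution to $\Theta_R$ is at most $C\sum_{r\ge r_0}R^2[\![\mathcal T(\tilde f_R,f_r)]\!]$. By (5.4), (5.5) and (5.6) respectively,
$$R^2[\![\mathcal T(\tilde f_R,f_r)]\!]\lesssim\lambda_RX\times\begin{cases}(r/R)^{\alpha/3},&r\le R^{9/10},\\ R\,r^{-7/6},&R^{9/10}<r\le R,\\ R^{5/6}r^{-1}(r/R)^{5/6+\alpha/3},&r>R.\end{cases}$$
The three dyadic sums are $O(R^{-\alpha/30})$, $O(R^{-1/20})$ and $O(R^{-1/6})$. This proves (7.1).

Multiplying the equation by $f_R$ and integrating gives $R^2[\![\int f_RQ^-dv]\!]\le C+\Theta_R$. Hence, by (6.3) and (4.1),
$$U_R\lesssim1+\Theta_R+\mu_*^{1/4}\tilde Y_R^{3/4}.$$
Since $R\ge T^\alpha$, we can choose $\varepsilon$ in (4.2) so that $(TR)^\varepsilon\le R^{\alpha/60}$. Together with (7.1), this yields
$$Y_R+U_R\lesssim R^{-\alpha/60}\lambda_RX_1\qquad(R\ge8r_0).$$
Thus $X\le Cr_0^{-\alpha/60}X+Cr_0^{16}\mu_*$. For large $T$ the first term on the right can be absorbed. Letting $A\to\infty$ completes Step 1.

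**Step 2. We bound $\mu_R$.**

Let
$$X'=\sup_R\frac{\mu_R}{T^{1/3}+TR^{-N}} .$$
Since $\mu_R\lesssim TR^{-2}$, this is finite, and the ratio is $O(1)$ both for bounded $R$ and for $R\ge T^{1/3}$. Since $Tr_0^{-N}\le1$, we have $\mu_*\lesssim(1+X')T^{1/3}$.

For $R_\beta\le R\le T^{1/3}$, integrate (6.2) and use Lemma 2 and (4.1):
$$\mu_R\le\beta\tilde\mu_R+CT^{1/3}+CR^{-1}\tilde Y_R+[\![1_H\rho_R]\!].$$

Suppose first that $R\le r_0^{20}$ and that $R$ exceeds a large fixed constant. Then (4.4), Young's inequality and Lemma 8 give
$$CR^{-1}\tilde Y_R\le CR^{-1}\tilde\mu_R+CT^{1/5+41\alpha}(1+\tilde\mu_R)^{3/10}\le\beta\tilde\mu_R+CT^{0.3},$$
$$[\![1_H\rho_R]\!]\lesssim R^3T^{0.29}\lesssim T^{0.3}.$$

If $R>r_0^{20}$, then Step 1, (4.1) and Cauchy–Schwarz give
$$R^{-1}\tilde Y_R\lesssim r_0^{-1}\mu_*,\qquad[\![1_H\rho_R]\!]\lesssim(T^{0.29}Y_R)^{1/2}\lesssim T^{-0.01}\mu_* .$$

Since $2\beta(2^N+2)\le\frac12$, we conclude that
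$$X'\le\tfrac12X'+C+o(1)(1+X')\qquad(T\to\infty).$$
So $X'\lesssim1$ and $\mu_*\lesssim T^{1/3}$. Inserting this in Step 1 finishes the proof. ∎

## 8. No loss of energy

Let $\psi_\ell(v)=|v|^2\zeta(|v|^2/\ell^2)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=1$ on $[0,1]$, and $\zeta=0$ on $[2,\infty)$.

**Proposition 11.** *For large $T$ and all $\ell\ge T^{1/3}$,*
$$\sup_{t\le T}\Big|\int\big(f(t)-f^{\rm in}\big)\psi_\ell\,dx\,dv\Big|\lesssim\frac{T\log\ell}{\ell^3}+T^{-1/400}\Big(\frac{T^{1/3}}\ell\Big)^{1/2}.$$

*Proof.* In (2.4), expand
$$L=ff_*-ff_*(f'+f'_*)+ff_*f'f'_* .$$
The quartic term integrates to zero by symmetry. Also, $\Delta\psi_\ell=0$ when all four vertices lie in $B_\ell$. Put
$$P_{r,R}=\iint\frac{f_r(v)f_R(v_*)}{\langle v-v_*\rangle}\,dv\,dv_* .$$

*The quadratic term.* Restrict to $|p|\le|q|$. Since $\|\nabla^2\psi_\ell\|_\infty\lesssim1$,
$$\Delta\psi_\ell=p\cdot\big(\nabla\psi_\ell(v)-\nabla\psi_\ell(v_*)\big)+O(|p|^2).$$
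The azimuthal mean of $p$ is $|p|^2(v_*-v)/|v_*-v|^2$. So the azimuthal mean of $\Delta\psi_\ell$ is $O(|p|^2)$. By (2.1), this term is at most
$$C\sum_{R\ge\ell/6}\ \sum_{r\le R}P_{r,R}\log R .$$

*The cubic terms.* By symmetry they are at most
$$C\int_{|p|\le|q|}W\,|\Delta\psi_\ell|\,f(v)f(v+p)f(v+q)\,d\Lambda .$$
Let $r\le R$ be the shell indices of $v$ and $v+q$, in increasing order. All vertices lie in $B_{6R}$, so only $R\ge\ell/6$ contributes.

The function $\psi_\ell$ is a uniformly Lipschitz function of $|v|^2$, and $|v'|^2-|v|^2=|v_*|^2-|v'_*|^2$. Hence $|\Delta\psi_\ell|\lesssim|p|(r+|p|)$, and
$$W|\Delta\psi_\ell|\lesssim\langle p\rangle^{-2}+r\langle p\rangle^{-3}1_{|p|\le r/2}.$$

Put $r_1=T^{1/30}$. Discard the factor $f(v+p)$, except in the second summand when $r\ge r_1$. Altogether,
$$\Big|\int Q\psi_\ell\,dv\Big|\lesssim\sum_{R\ge\ell/6}(E_R^1+E_R^2+E_R^3),$$
where
$$E_R^1=\log R\sum_{r<r_1}rP_{r,R},\qquad E_R^2=\log R\sum_{r_1\le r\le R}P_{r,R},$$
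$$E_R^3=\sum_{r_1\le r\le R}r\big(\mathcal T(\tilde f_r,f_R)+\mathcal T(\tilde f_R,f_r)\big).$$
Write $R=\theta T^{1/3}$. By Proposition 10,
$$Y_r\lesssim Y:=T^{1/3+17\alpha}\theta^\alpha\qquad(r_0\le r\le2R).$$

*Estimate of $E^1_R$.* For $r<r_1$,
$$rP_{r,R}\lesssim rR^{-1}\rho_R\rho_r\lesssim R^{-1}\rho_R\,r^2\big(m_r+Z(f_r-\bar f_r)^{1/2}\big).$$
Since $\sum_rr^2m_r\lesssim1$, the terms containing $m_r$ contribute $O(TR^{-3}\log R)$ to $[\![E_R^1]\!]$. For the other terms, (4.3) and $\|\rho_R\|_{3/2}^2\le m_R\|\rho_R\|_3$ give
$$\|Z(f_r-\bar f_r)^{1/2}\|_{L^2_tL^3_x}\lesssim T^{1/4+\alpha},\qquad\|\rho_R\|_{L^2_tL^{3/2}_x}\lesssim R^{-1}(TY)^{1/4}.$$
Their contribution is therefore at most
$$Cr_1^2\,R^{-2}\,T^{1/2+\alpha}\,Y^{1/4}\log R. \tag{8.1}$$

*Estimate of $E^2_R$.* By Cauchy–Schwarz,
$$P_{r,R}\le(\rho_r\rho_R)^{1/2}(Z_rZ_R)^{1/4}\lesssim(rR)^{-1/2}\rho_R^{1/2}(y_r+y_R)^{3/4}.$$
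Hölder's inequality then gives
$$[\![E_R^2]\!]\lesssim r_1^{-1/2}R^{-3/2}\,T^{1/4}\,Y^{3/4}\log R. \tag{8.2}$$

*Estimate of $E^3_R$.* By (5.5) and (5.6),
$$[\![E_R^3]\!]\lesssim r_1^{-1/6}R^{-1}Y. \tag{8.3}$$

Up to a factor $CT^{17\alpha}\theta^\alpha\log R$, the bounds (8.1)–(8.3) are
$$T^{-1/60}\theta^{-2},\qquad T^{-1/60}\theta^{-3/2},\qquad T^{-1/180}\theta^{-1}.$$
Since $\frac1{180}-17\alpha>\frac1{400}$, each of (8.1)–(8.3) is $O(T^{-1/400}\theta^{-1/2})$. Summing over dyadic $R\ge\ell/6$ proves the proposition. ∎

### End of the proof of Theorem 1

Fix a large $T$ and let $\ell\to\infty$ in Proposition 11. This shows that energy is conserved.

By Lemma 2 there is a sequence $T\to\infty$ along which
$$\log T\int_{T/2}^T\!\int D\,dx\,dt\to0. \tag{8.4}$$
Otherwise, summing over $T=2^j$ would give infinite total dissipation.

Fix $K\ge1$, a dyadic number $R_0$, and $\beta\in(0,1)$. Take $\ell=(KT\log T)^{1/3}$ and average Proposition 11 over $t\in[T/2,T]$. Using Proposition 5 on $\{\langle v\rangle<R_0\}$, we obtain
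$$\int|v|^2f^{\rm in}\le\int|v|^2F+\frac CK+o(1)+\frac8T\sum_{R_0\le R\le2\ell}R^2\int_{T/2}^Tm_R\,dt. \tag{8.5}$$

By Proposition 10, the shells $R_0\le R\le r_0$ contribute at most $CR_0^{2-N}+o(1)$.

For $2r_0\le R\le2\ell$, apply (6.2) with the present $\beta$ and its bad set $H_\eta$. In this range $\tilde Y_R\lesssim T^{0.34}$ for large $T$. Hence
$$[\![\tilde Z_R]\!]\lesssim R^{-2}T^{0.34},\qquad[\![1_{H_\eta}\rho_R]\!]\le C_\beta(T^{0.29}Y_R)^{1/2}\le C_\beta T^{0.315}.$$
These shells therefore contribute to (8.5) at most
$$C\beta+\frac{C_\beta}T\Big(\ell^3\int_{T/2}^T\!\int D\,dx\,dt+\ell\,T^{0.34}+\ell^2T^{0.315}\Big),$$
where $C$ is independent of $\beta$. By (8.4), this equals $C\beta+o(1)$.

Let $T\to\infty$ along the sequence. Then let $K,R_0\to\infty$ and $\beta\to0$. We get $\int|v|^2f^{\rm in}\le\int|v|^2F$, and Proposition 5 gives equality. So $F$ is the equilibrium with the mass, momentum and energy of $f^{\rm in}$.

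Finally, $f(t)$ and $F$ have equal mass and energy. Therefore
$$\int\langle v\rangle^2|f(t)-F|\,dx\,dv=2\int\langle v\rangle^2(F-f(t))_+\,dx\,dv ,$$
which tends to $0$ by Proposition 5 and dominated convergence. ∎
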